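\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{nektheorem}{Nekrashevych's Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Can}{\mathfrak{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\ga}{\mathsf{a}}
\newcommand{\gb}{\mathsf{b}}
\newcommand{\gc}{\mathsf{c}}
\newcommand{\gd}{\mathsf{d}}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title{Finitely presented simple groups with Dehn function $n^\alpha$}
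\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every rational $\alpha>4$, and for a dense set of irrational $\alpha>4$, we construct a finitely presented simple group with Dehn function $n^\alpha$. We also show that all contracting R\"over--Nekrashevych groups have polynomially bounded Dehn functions, and that those of Thompson's group $V$ and R\"over's group are quadratic up to logarithmic factors. The upper bounds come from filling loops in a Stein space and carrying the fillings back to the group at polylogarithmic cost.
\end{abstract}

\maketitle
\thispagestyle{empty}

\noindent The \emph{Dehn function} $\delta(n)$ of a finitely presented group is the largest number of relators needed to fill a loop of length at most $n$ in its Cayley graph. One writes $f\preceq g$ if $f(n)\le Cg(Cn)+Cn$ for some $C$, and $f\simeq g$ if also $g\preceq f$. Up to $\simeq$, the Dehn function is a quasi-isometry invariant \cite{bridson02}. The exponents $\alpha$ for which $n^\alpha$ is a Dehn function are dense in $[2,\infty)$ \cite{brady00}, and above $4$ they are almost completely characterized \cite{sapir02}. Far less is known for infinite simple groups. The Burger--Mozes groups \cite{burger00} and Thompson's group $T$ \cite{migliorini25} have quadratic Dehn function, Guba bounded that of $V$ by $n^{11}$ \cite{guba00}, and Zaremsky found simple groups whose Dehn functions are at least exponential \cite{zaremsky}. To our knowledge, no simple group has been shown to have a Dehn function that is polynomially bounded but not quadratic. We produce many such groups and determine their Dehn functions exactly.

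\begin{maintheorem}
Let $q,b\ge2$ be integers such that $\alpha=1+\log_q b>4$. Then there is a finitely presented simple group with Dehn function $\simeq n^\alpha$.
\end{maintheorem}

Taking $q$ and $b$ to be powers of $2$ gives every rational number greater than $4$. Taking $q$ to be a large prime gives a dense set of irrational ones. The groups have finite index in R\"over--Nekrashevych groups $V_d(G)$, where $G$ is a lamplighter group with a contracting action. The upper bound does not depend on this choice of $G$.

\begin{theoremA}
If $G$ is a contracting self-similar group, then the Dehn function of $V_d(G)$ is bounded by a polynomial.
\end{theoremA}

By the Main Theorem and its proof, the degree can be arbitrarily large. For the two best known examples we find the exponent.

\begin{theoremB}
The Dehn functions of the Higman--Thompson groups $V_d$, including $V=V_2$, and of R\"over's group satisfy
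\[
n^2\preceq\delta(n)\preceq n^2(\log n)^2(\log\log n)^3 .
\]
\end{theoremB}

We do not decide whether the logarithms can be removed, nor whether exponents in $(2,4]$ occur for simple groups.

The method comes from the study of finiteness properties. Following Stein \cite{stein92}, Fluch, Marschler, Witzel and Zaremsky \cite{fluch13} let a Thompson-like group act on a \emph{Stein space}, where only elementary moves are allowed and moves on different pieces are independent. They then use Morse theory to push spheres into a cocompact part of that space. We make both steps quantitative for loops. In the Stein space a loop can be filled by hand. In place of Morse theory, we store the pieces of each vertex in a balanced tree, so that an elementary move becomes a word of logarithmic length. This bounds $\delta(n)$ in terms of $\delta(C\log n)$, and an induction finishes the argument. The lower bound is obtained by averaging over the Cantor set.

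Section~\ref{sec:groups} introduces the groups. The Stein space is built and compared with the Cayley graph in Section~\ref{sec:stein}. In Section~\ref{sec:fill} we fill loops and obtain Theorems A and B. Section~\ref{sec:lower} contains the lower bound and completes the proof of the Main Theorem.

% --------------------------------------------------------------------

\section{The R\"over--Nekrashevych groups}
\label{sec:groups}

Elements of $V_d(G)$ cut the Cantor set into finitely many cones, rearrange them, and apply an element of $G$ inside each. We recall the formalism and then describe our examples. Throughout, $C$ denotes a constant that depends only on the group and the choices made for it, and that may change from line to line.

\subsection{Bricks and the group $V_d(G)$}

Let $A$ be an alphabet with $d\ge2$ letters, and let $\Can$ be the space of infinite words over $A$. We identify a finite word $u$ with the map $\xi\mapsto u\xi$, whose image is the \emph{cone} $u\Can$. Juxtaposition denotes composition of maps. An automorphism $g$ of the rooted tree of finite words acts on $\Can$, and its \emph{section} $g|_u$ is defined by
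\[
gu=g(u)\,g|_u .
\]
A group $G$ of such automorphisms is \emph{self-similar} if it is closed under taking sections.

\begin{definition}
A \emph{brick} is an injective map $\beta\colon\Can\to\Can$ for which there is a finite partition of $\Can$ into cones $u_i\Can$ with $\beta u_i=v_ig_i$, where the $v_i$ are words and $g_i\in G$. The \emph{R\"over--Nekrashevych group} $V_d(G)$ is the group of bijective bricks.
\end{definition}

For trivial $G$ this is the Higman--Thompson group $V_d$, which is finitely generated and has finite abelianization \cite{higman74}. Let $\iota_u(g)$ act as $u\xi\mapsto ug(\xi)$ on $u\Can$ and trivially elsewhere. For non-empty words $u$ and $v$, a single element of $V_d$ conjugates $\iota_u(g)$ to $\iota_v(g)$ for all $g$. For every $k$ we have
\begin{equation}\label{eq:expand}
\iota_u(g)=\pi\prod_{|v|=k}\iota_{uv}(g|_v),
\end{equation}
where $\pi\in V_d$ permutes the cones $uv\Can$ as $g$ permutes the words $v$. The group $V_d(G)$ is generated by $V_d$ and the $\iota_u(g)$ with $|u|=1$ and $g$ in a generating set of $G$.

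The group $G$ is \emph{contracting} if some finite set contains all sufficiently deep sections of each element of $G$. The smallest such set is the \emph{nucleus} $\calN$. It contains $1$ and is closed under inverses and sections \cite[Section~2.11]{nekrashevych05}.

\begin{nektheorem}\cite[Theorems~4.7 and~5.9]{nekrashevych18}
For every self-similar group $G$, the commutator subgroup of $V_d(G)$ is simple. If $G$ is contracting, then $V_d(G)$ is finitely presented.
\end{nektheorem}

We need to keep track of the rate of contraction.

\begin{definition}
Let $q\ge2$ and $k\ge1$. A finite generating set $S$ of $G$ is \emph{$(q,k)$-contracting} if it contains $1$, is closed under inverses and sections, and satisfies $(s_1\cdots s_q)|_v\in S$ whenever $s_1,\dots,s_q\in S$ and $|v|=k$. Its \emph{exponent} is $\alpha=k\log_q d$, so that $d^k=q^\alpha$.
\end{definition}

\begin{observation}\label{obs:nucleus}
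A group with a $(q,k)$-contracting set is contracting, since passing to a section of depth $k$ reduces word length from $N$ to at most $\lceil N/q\rceil$. Conversely, if $G$ is contracting, then $V_d(G)=V_d(\langle\calN\rangle)$, and $\calN$ is a $(2,k)$-contracting set for $\langle\calN\rangle$ for all large $k$.
\end{observation}

Given a finite set $S\subseteq G$, choose a finite presentation of $V_d(G)$ whose generators include the non-trivial $\iota_u(s)$ with $|u|\le3$ and $s\in S$. Let $a(N)$ be the largest area of a word
\[
\iota_u(s_1)\cdots\iota_u(s_N)\qquad\text{with } |u|\le3,\quad s_i\in S,\quad s_1\cdots s_N=1 .
\]
Trivial letters are omitted, so $a$ is non-decreasing when $1\in S$. The recursion in the next proof is the one behind the standard solution of the word problem in contracting groups \cite[Section~2.13]{nekrashevych05}.

\begin{lemma}\label{lem:cone}
If $S$ is $(q,k)$-contracting with exponent $\alpha>2$, then $a(N)\le CN^\alpha$.
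\end{lemma}

\begin{proof}
Substitute \eqref{eq:expand} for every letter of such a word. Move the permutations to the left, where they cancel, and sort the remaining letters according to their cones. This takes $O(N^2)$ applications of finitely many relations. The result is a product, over the $d^k$ words $v$ of length $k$, of words
\[
\iota_{uv}(s_1')\cdots\iota_{uv}(s_N'),\qquad s_i'=s_i|_{s_{i+1}\cdots s_N(v)},
\]
each representing $1$. A product of at most $q$ consecutive $s_i'$ is a section of depth $k$ of a product of at most $q$ elements of $S$, so it lies in $S$. At a cost of $O(N)$ we can therefore shorten each of these words to $\lceil N/q\rceil$ letters. At a further cost of $O(N)$ we conjugate it, letter by letter, into a cone of depth one. Thus
\[
a(N)\le d^k\,a(\lceil N/q\rceil)+CN^2 .
\]
As $d^k=q^\alpha>q^2$, this gives $a(q^m)\le Cq^{\alpha m}$.
\end{proof}

\subsection{The lamplighter examples}\label{sec:examples}

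Fix $q,b\ge2$. Put $A=\{0,\dots,q-1\}\times\Z/b$ and $d=qb$. A point of $\Can$ is then a pair $(z,y)$, where $z=\sum_{i\ge0}z_iq^i$ is a $q$-adic integer and $y=(y_0,y_1,\dots)$ is a sequence in $\Z/b$. Define
\[
t(z,y)=(z+1,y),\qquad \lambda(z,y)=(z,y+\chi(z)),
\]
where $\chi(z)_j=1$ if $q^j$ divides $z$, and $\chi(z)_j=0$ otherwise. The section of $t$ at a letter $(i,c)$ is $t$ if $i=q-1$, and that of $\lambda$ is $\lambda$ if $i=0$. All other sections at letters are trivial. So $L_{q,b}=\langle t,\lambda\rangle$ is self-similar. The conjugates of $\lambda$ by powers of $t$ commute and have order $b$. In fact $L_{q,b}\cong\Z/b\wr\Z$, though we will not use this.

\begin{lemma}\label{lem:example}
The group $L_{q,b}$ has a $(q,1)$-contracting set, of exponent $1+\log_qb$. The abelianization of $V_d(L_{q,b})$ is finite.
\end{lemma}

\begin{proof}
The \emph{walk} of a word in $t^{\pm1},\lambda^{\pm1}$ is the sequence of exponent sums of $t$ in its suffixes. Its \emph{range} is the largest value minus the smallest. Let $S$ consist of the elements represented by words of range at most $1$. Such an element is determined by the end point of the walk and by the exponent sums of $\lambda$, modulo $b$, at the two visited positions. Hence $S$ is finite. It is closed under inverses and contains $1$, $t$ and $\lambda$.

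A concatenation of at most $q$ words of range at most $1$ has range at most $q$. Computing its section at $(i,c)$ letter by letter gives a word whose walk takes the values $\lfloor(i+p)/q\rfloor$, where $p$ runs through the original walk. This word has range at most $1$, which proves the first claim.

The abelianization is generated by the finite image of $V_d$ and by the classes of $\iota_u(\lambda)$ and $\iota_u(t)$ for one letter $u$. The first class has finite order. By \eqref{eq:expand} with $k=1$, the second equals $b$ times itself modulo the image of $V_d$, so it has finite order as well.
\end{proof}

% --------------------------------------------------------------------

\section{The Stein space for $V_d(G)$}
\label{sec:stein}

Let $G$ be contracting and put $\Gamma=V_d(G)$. Let $S\subseteq G$ be a finite symmetric set containing $1$, such that $V_d$ and the elements $\iota_u(s)$ with $s\in S$ generate $\Gamma$. Fix a finite presentation whose generating set is symmetric, consists of non-trivial elements of these two kinds, and includes those $\iota_u(s)$ with $|u|\le3$. We take its Dehn function $\delta$ to be at least $1$.

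The space below is a two-dimensional version of the complexes in \cite{stein92,farley05,fluch13,belk16}. No result about those complexes will be needed.

\begin{definition}
A vertex of the \emph{Stein space} $X$ is a finite set $x$ of bricks whose images partition $\Can$, with $|x|\equiv1\pmod{d-1}$. Two vertices span an edge if they differ by one of the following \emph{moves}:
\begin{itemize}
\item a \emph{split} replaces a brick $\beta$ by the $d$ bricks $\beta c$, $c\in A$;
\item a \emph{merge} is the inverse of a split;
\item a \emph{twist} replaces a brick $\beta$ by $\beta s$, where $s\in S\setminus\{1\}$.
\end{itemize}
A $2$-cell is attached along every closed edge path of length at most $d+4$.
\end{definition}

Any $d$ bricks of a vertex can be merged, in any order. The graph $X^{(1)}$ is locally finite. The group $\Gamma$ acts on $X$ by postcomposition, and it is simply transitive on the vertices $\{\gamma\}$ with one brick. The \emph{cost} of a homotopy of edge paths is the number of $2$-cells crossed. Inserting or deleting a backtrack is free, and homotopies of loops need not fix a base point.

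\begin{observation}\label{obs:slide}
If a move uses none of the bricks produced by the preceding move, then the two moves span a square and can be interchanged at cost $1$. In particular, suppose that a merge or twist produces a brick which is next used by the move $f$. Then the merge or twist can be slid forward until it immediately precedes $f$, at a cost of at most the length of the path.
\end{observation}

For each generator $\sigma$, fix a path from $\{1\}$ to $\{\sigma\}$ consisting of some splits, at most one twist and some merges. A word $w$ of length $n$ representing $1$ then gives a loop $\hat w$ in $X$ based at $\{1\}$. It has length at most $Cn$, and its vertices have at most $C$ bricks.

A filling of $\hat w$ will pass through vertices with many bricks, and we have to turn these into group elements. Birget used balanced trees to find short words for individual elements of $V$ \cite{birget04}. Here one tree has to serve all vertices of a filling at once.

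Let $\mathcal T$ be a finite tree whose nodes have valence at most $3$, with a fixed linear order on the nodes. A \emph{placement} $\pi$ of a vertex $x$ distributes its bricks over the nodes, putting a list of at most $d+1$ bricks at each node. To \emph{compress} a list means to replace its first $d$ entries by their merge, repeatedly, until fewer than $d$ entries remain.

Given a node $r$, orient $\mathcal T$ towards $r$ and work inwards. Each node concatenates the lists it receives, in the order of their senders, appends its own list, compresses, and passes the result on. The final list at $r$ has between $1$ and $d-1$ entries, and its length is congruent to $1$ modulo $d-1$. So it consists of one bijective brick, which we call $[x,\pi,r]\in\Gamma$.

\begin{lemma}\label{lem:step}
Let $r$ and $r'$ be equal or adjacent nodes, and let $\pi$ and $\pi'$ be placements of $x$ and $x'$ that agree outside $\{r,r'\}$. Suppose that $x'=x$, or that $x'$ arises from $x$ by one move on bricks placed at $r$ and $r'$. Then $[x,\pi,r]$ and $[x',\pi',r']$ have word distance at most $C$, where $C$ does not depend on $\mathcal T$.
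\end{lemma}

\begin{proof}
At most four lists enter $\{r,r'\}$ from outside, and they are the same in both computations. Together with the bricks placed at $r$ and $r'$ they form vertices $z$ and $z'$ of $X$, each with at most $4(d-1)+2(d+1)$ bricks. These vertices are equal or adjacent, and the two group elements are obtained from them by merges. So the two elements, viewed as vertices, lie at bounded distance in $X$. Since $X^{(1)}$ is locally finite, their quotient lies in a fixed finite subset of $\Gamma$.
\end{proof}

A \emph{twist loop} is a loop with vertices $y\cup\{\beta_j\}$, where $y$ is a fixed set of bricks and $\beta_j=\beta_{j-1}s_j$ with $s_j\in S$. Note that the product of the $s_j$ is trivial, because bricks are injective.

\begin{proposition}\label{prop:transfer}
Suppose that $\hat w$ is homotopic, at cost $m$, to a possibly empty concatenation of twist loops of lengths $N_1,\dots,N_p$. Put $E=2+|w|+m+\sum_iN_i$. Then
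\[
\Area(w)\le CE\,\delta(C\log E)+\sum_i a(N_i).
\]
\end{proposition}

\begin{proof}
By van Kampen's lemma, $\hat w$ bounds a planar diagram $D$ with $O(E)$ edges, whose faces are at most $m$ cells of $X$ and some of the given twist loops. The diagram is connected and contains the vertex $\{1\}$, and each edge introduces at most $d$ new bricks. Hence only $O(E)$ bricks occur in the vertices of $D$.

Choose $\mathcal T$ of radius $O(\log E)$ about a node $o$, large enough to give each of these bricks its own \emph{home} at a node other than $o$. For a vertex $x$ of $D$ put $\Phi(x)=[x,\pi,o]$, where $\pi$ places every brick at its home. Then $\Phi(\{\gamma\})=\gamma$.

Suppose that $x$ and $x'$ are adjacent. For each of the at most $d$ bricks removed by the move, walk $r$ from $o$ to the home of that brick, and walk back carrying the brick along. Perform the move at $o$, and deliver the new bricks to their homes in the same way. Lemma~\ref{lem:step} applies to every step, so $\Phi(x)$ and $\Phi(x')$ are at distance $O(\log E)$. Extend $\Phi$ over the edges of $D$ by geodesics in the Cayley graph.

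Each cell of $X$ in $D$ now gives a loop of length $O(\log E)$. So does each letter of $w$, taken together with the image of its path in $\hat w$. All these loops have total area at most $CE\,\delta(C\log E)$.

It remains to treat a twist loop with vertices $x_j=y\cup\{\beta_j\}$. Let $\eta_j=[x_j,\pi_j,o]$, where $\pi_j$ places $y$ at home and $\beta_j$ at $o$. As above, $\eta_j$ is at distance $O(\log E)$ from $\Phi(x_j)$. At most three merges take place at $o$, in a pattern that does not depend on $j$. So there is a fixed word $u$ with $|u|\le3$ such that $\eta_ju=\beta_j$, and the $\eta_j$ agree outside $u\Can$. It follows that $\eta_j=\eta_{j-1}\iota_u(s_j)$. If the twist loop has length $N$, then the loop through the $\eta_j$ has area at most $a(N)$, and it is joined to the image under $\Phi$ by $N$ loops of length $O(\log E)$. Summing over the twist loops gives the estimate.
\end{proof}

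The function $\delta$ appears on both sides of this inequality, which turns out to be harmless.

\begin{observation}\label{obs:bootstrap}
Suppose that $\delta(n)\le Cn^{\alpha'}\delta(C\log n)+Cn^\alpha$ for all $n\ge2$, where $\alpha'<\alpha$. Then $\delta(n)=O(n^\alpha)$. Indeed, choose $n_0$ so that $1\le C\log n<n$ and $Cn^{\alpha'}(C\log n)^\alpha\le n^\alpha/2$ for $n\ge n_0$. Choose $K\ge2C$ with $\delta(n)\le Kn^\alpha$ for $1\le n\le n_0$. Induction extends this last bound to all $n$.
\end{observation}

% --------------------------------------------------------------------

\section{Filling loops in the Stein space}
\label{sec:fill}

We begin with the groups of Theorem B, where loops can be contracted by cancellation alone. R\"over's group \cite{roever99} is $V_2(G)$ for the first Grigorchuk group $G=\langle\ga,\gb,\gc,\gd\rangle$, which is contracting. Here $\ga\in V_2$ changes the first letter. The other generators fix the first letter and have sections
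\[
\gb=(\ga,\gc),\qquad\gc=(\ga,\gd),\qquad\gd=(1,\gb).
\]
For R\"over's group we take $S$ to be the Klein four-group $\{1,\gb,\gc,\gd\}$, and for $V_d$ we take $S=\{1\}$. The next proof combines the dipole reduction of \cite{guba97} with weights in the style of \cite{bartholdi98}.

\begin{lemma}\label{lem:quadratic}
In both cases, every loop of length $n$ in $X$ can be contracted at cost $O(n^2)$.
\end{lemma}

\begin{proof}
Give merges weight $0$, splits weight $3$, and twists by $\gb,\gc,\gd$ weights $5,4,3$ respectively. A loop has as many merges as splits, so its length is at most its weight, which is initially at most $5n$. It is enough to lower the weight of a non-empty loop at a cost proportional to its length. We read the loop cyclically and use Observation~\ref{obs:slide} to make moves consecutive.

Suppose that a brick produced by a twist is next used by a twist. As $S$ is a group, the two can be replaced by at most one twist. Their weight drops from at least $6$ to at most $5$. This case always occurs in a non-empty loop without splits.

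Otherwise, choose a split whose input has maximal image $U$ among the inputs of all splits, and trace this input backwards. It may come from a twist, which does not change the image. It cannot come from a split, by maximality, and it is not present throughout the loop. So it comes from a merge, either directly or through a single twist.

If it comes directly from a merge, then the merge and the split cancel. In the remaining case a merge, a twist by $g\in\{\gb,\gc,\gd\}$ and a split together replace two bricks $\beta0,\beta1$ by $\beta0\,g|_0$ and $\beta1\,g|_1$. The same effect is achieved by twisting $\beta1$ by $g|_1$ and, if $g|_0=\ga$, splitting $\beta0$ and merging its halves in the opposite order. The old and new paths bound a $2$-cell. For $g=\gb,\gc,\gd$, the weight of these moves falls from $8$ to $7$, from $7$ to $6$ and from $6$ to $5$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem B]
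Lemma~\ref{lem:quadratic} and Proposition~\ref{prop:transfer} give
\[
\delta(n)\le Cn^2\delta(C\log n).
\]
Hence $\delta(n)=O(n^3)$ by Observation~\ref{obs:bootstrap}. Substituting this into the displayed inequality gives $\delta(n)=O(n^2(\log n)^3)$, and substituting once more gives the stated upper bound. The groups contain $\Z^2$, so they are not hyperbolic, and their Dehn functions are therefore at least quadratic \cite{bowditch95}.
\end{proof}

From now on $S$ is a $(q,k)$-contracting set with exponent $\alpha$. Fix a loop $x_0,\dots,x_n=x_0$ in $X$ with $x_0=\{1\}$ and $|x_i|\le C$ for all $i$. We will push it to vertices whose bricks have the same images at all times. An \emph{expansion} of a vertex is a vertex obtained from it by splits. An expansion of a given vertex is determined by the images of its bricks.

\begin{lemma}\label{lem:atoms}
There is a partition $\calA$ of $\Can$ into at most $1+(d-1)n$ sets, such that every $x_i$ has an expansion $y_i$ whose set of images is $\calA$.
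\end{lemma}

\begin{proof}
We construct $\calA$ and $y_0,\dots,y_i$ by induction on $i$, so that bricks of different $y_j$ with the same image differ by right multiplication by an element of $G$. Start with $y_0=x_0$, and consider the move from $x_i$ to $x_{i+1}$.

If it is a merge, or a split of a brick not in $y_i$, put $y_{i+1}=y_i$. If it is a twist from $\beta$ to $\beta s$, replace each brick $\beta v$ of $y_i$ by
\begin{equation}\label{eq:twist}
(\beta s)v'=\beta v\,s|_{v'},\qquad\text{where } s(v')=v .
\end{equation}
Finally, suppose that it splits a brick $\beta\in y_i$. Each $y_j$ with $j\le i$ contains a brick $\beta g$ with $g\in G$, and we split that brick. Since $\beta gc=\beta\,g(c)\,g|_c$, the inductive condition survives, and $\calA$ gains $d-1$ sets. Now put $y_{i+1}=y_i$.
\end{proof}

We call the members of $\calA$ \emph{atoms}. By uniqueness of expansions, $y_n=y_0$, and $y_{i+1}=y_i$ whenever the move at time $i$ is a split or a merge. When it is a twist, $y_{i+1}$ is given by \eqref{eq:twist}, and so arises from $y_i$ by twisting each brick at most once. Following the brick with image $U$ through $y_0,\dots,y_n$, while keeping the other bricks of $y_0$ fixed, gives a twist loop $\ell_U$ of length at most $n$.

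\begin{lemma}\label{lem:separate}
The loop is homotopic, at cost $O(n^4)$, to the concatenation of the loops $\ell_U$, $U\in\calA$.
\end{lemma}

\begin{proof}
Choose a path $p_i$ of at most $n$ splits from $x_i$ to $y_i$, with $p_n=p_0$. Two such paths use the same splits in different orders, so they are homotopic at cost $O(n^2)$. This handles the edges $x_ix_{i+1}$ that are splits or merges.

If the edge is a twist, consider this twist followed by $p_{i+1}$. Whenever a twist produces a brick that is next used by a split, make the two moves consecutive. Then replace them by a split followed by at most $d$ twists by sections, crossing a cell of perimeter at most $d+3$. This happens at most once for each split. The twists present at any stage have disjoint images, which are unions of atoms, so the path always has length $O(n)$. At a total cost of $O(n^2)$ we arrive at $p_i$ followed by the twists from $y_i$ to $y_{i+1}$.

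So at cost $O(n^3)$ the loop becomes a loop of $O(n^2)$ twists through $y_0,\dots,y_n$. Twists on different atoms commute, and sorting them by atom costs $O(n^4)$.
\end{proof}

Applying Lemma~\ref{lem:cone} to each $\ell_U$ separately would lose a factor of $n$. The following lemma removes this loss. It expresses the fact that a twist has little effect on an atom lying far below it.

\begin{lemma}\label{lem:shorten}
Each $\ell_U$ is homotopic, at cost at most $n$, to a twist loop of some length $N_U$, in such a way that $\sum_{U\in\calA}N_U^\alpha\le Cn^\alpha$.
\end{lemma}

\begin{proof}
Fix $U$. The brick of $y_i$ with image $U$ has the form $\beta_iv_i$ with $\beta_i\in x_i$. Put $h_i=h_i(U)=|v_i|$, and note that $|h_{i+1}-h_i|\le1$. For $0\le h\le h_i$, let $\beta_i^{h}$ be the brick obtained from $\beta_iv_i$ by deleting the last $h$ letters of $v_i$. These bricks have two properties.
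\begin{enumerate}
\item If $h\le\min(h_i,h_{i+1})$, then $\beta^h_{i+1}\in\beta^h_iS$. Indeed, the two bricks are equal unless the move twists $\beta_i$, and then they differ by a section of an element of $S$.
\item If $\beta_j^{h+k}=\beta_i^{h+k}g$ with $g\in G$, then $\beta_j^h=\beta_i^h\,g|_v$ for some $v$ of length $k$. Indeed, write $\beta_j^h=\beta_j^{h+k}v=\beta_i^{h+k}g(v)\,g|_v$. The image of $\beta_i^{h+k}g(v)$ contains $U$, so this brick is $\beta_i^h$.
\end{enumerate}

Define the \emph{level} of the step from $i$ to $i+1$ to be $\lfloor\min(h_i,h_{i+1})/k\rfloor$. An \emph{$m$-block} is a sequence of consecutive steps of level at least $m$ such that $\beta_j^{mk}\in\beta_i^{mk}S$ for any two times $i,j$ in it, end points included. By (1), a single step of level at least $m$ is an $m$-block. By (2) and contraction, a union of at most $q$ consecutive $(m+1)$-blocks is an $m$-block.

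Let $c_m$ be the number of steps of level exactly $m$. Let $B_m$ be the least number of $m$-blocks that partition the steps of level at least $m$. A maximal run of steps of level at least $m+1$ either starts at time $0$ or is preceded by a step of level exactly $m$, so there are at most $c_m+1$ such runs. Grouping the $(m+1)$-blocks of each run $q$ at a time gives
\[
B_m\le c_m+\frac{B_{m+1}}{q}+(c_m+1).
\]
We have $B_m=0$ for large $m$. The step starting at time $i$ has level at least $h_i/k-2$, and $q^{1/k}=d^{1/\alpha}$. Therefore
\[
B_0\le2+2\sum_m c_mq^{-m}\le2+2q^2\sum_{i=0}^{n-1}d^{-h_i(U)/\alpha}.
\]

Using cells of perimeter at most $3$, we can replace the part of $\ell_U$ in each $0$-block by at most one twist. This costs at most $n$ in all, and leaves a twist loop of length $N_U\le B_0$.

Finally we let $U$ vary. For fixed $i$, the cones $v_i\Can$ belonging to the atoms in one brick of $x_i$ partition $\Can$. Hence $\sum_Ud^{-h_i(U)}=|x_i|\le C$. Minkowski's inequality now yields
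\[
\Bigl(\sum_UN_U^\alpha\Bigr)^{1/\alpha}
\le2|\calA|^{1/\alpha}+2q^2\sum_{i=0}^{n-1}\Bigl(\sum_Ud^{-h_i(U)}\Bigr)^{1/\alpha}\le Cn,
\]
where we used that $\alpha\ge1$ in all cases of interest; for the remainder of the paper $\alpha>4$.
\end{proof}

\begin{corollary}\label{cor:upper}
If $G$ has a $(q,k)$-contracting set of exponent $\alpha>4$, then the Dehn function of $V_d(G)$ is $O(n^\alpha)$.
\end{corollary}

\begin{proof}
Apply Lemmas~\ref{lem:separate} and~\ref{lem:shorten} to $\hat w$, where $|w|\le n$. Then Proposition~\ref{prop:transfer} applies with $E=O(n^4)$. Together with Lemma~\ref{lem:cone} it gives
\[
\delta(n)\le Cn^4\delta(C\log n)+Cn^\alpha .
\]
Now use Observation~\ref{obs:bootstrap}.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Observation~\ref{obs:nucleus} we may assume that $G$ has a $(2,k)$-contracting set with $k\ge5$. Its exponent is at least $5$, so Corollary~\ref{cor:upper} applies.
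\end{proof}

% --------------------------------------------------------------------

\section{The lower bound and proof of the Main Theorem}
\label{sec:lower}

We return to $\Gamma=V_d(L_{q,b})$, where $d=qb$. The orbits of $L_{q,b}$ resemble Laakso's spaces \cite{laakso00}: they consist of parallel lines that are joined at sparse sets of points, and so have holes at every scale. We write down a relation that goes around a large hole from every starting point. A filling must then magnify every point of $\Can$ at some vertex, while a single vertex can magnify only a set of small measure.

Fix a finite presentation of $\Gamma$, with relators of length at most $R$. Its generators will be a symmetric generating set of $V_d$ together with the elements $\iota_u(t^{\pm1})$ and $\iota_u(\lambda^{\pm1})$ for $|u|\le1$. In this section words are read from right to left. So adjacent vertices of a van Kampen diagram carry labels $\phi$ and $\sigma\phi$, with $\sigma$ a generator.

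Let $\phi\in\Gamma$, let $\xi=(z,y)$, and write $\phi(\xi)=(z',y')$. Choose a cone $u\Can$ containing $\xi$ with $\phi u=vg$ and $g\in L_{q,b}$, and put
\[
\kappa(\phi,\xi)=|u|-|v|,\qquad\rho(\phi,\xi)=q^{\kappa(\phi,\xi)}z'-z .
\]
Near $\xi$ the map $\phi$ multiplies the uniform probability measure on $\Can$ by $d^{\kappa}$, so $\kappa$ is well defined. Since $g$ changes the first coordinate by adding an integer, $\rho$ is constant on $u\Can$ and lies in $\Z[1/q]$. We may therefore regard $\rho$ as a real number. We have
\begin{equation}\label{eq:cocycle}
\begin{aligned}
\kappa(\sigma\phi,\xi)&=\kappa(\phi,\xi)+\kappa(\sigma,\phi(\xi)),\\
\rho(\sigma\phi,\xi)&=\rho(\phi,\xi)+q^{\kappa(\phi,\xi)}\rho(\sigma,\phi(\xi)).
\end{aligned}
\end{equation}

\begin{observation}\label{obs:measure}
The set of $\xi$ with $\kappa(\phi,\xi)\ge i$ has measure at most $d^{-i}$, because its image under $\phi$ has measure at most $1$.
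\end{observation}

\begin{observation}\label{obs:digits}
There is an integer $c\ge1$ with the following properties, for every generator $\sigma$ and every point $\xi=(z,y)$ with image $\sigma(\xi)=(z',y')$. First, $|\rho(\sigma,\xi)|\le c$. Second, for $i\ge c$ we have $y'_{i-\kappa(\sigma,\xi)}=y_i$, unless $z\equiv r\pmod{q^i}$ for some integer $r$ with $|r|\le c$. Indeed, the only generators that alter deep entries of $y$ are the $\iota_u(\lambda^{\pm1})$, and for these the condition follows from the definition of $\lambda$.
\end{observation}

Fix an integer $c_1\ge c$ with $(R+1)cq^{-c_1}<1/2$. For $j\ge c_1$ put $M=q^j$ and
\[
W=t^{-M}(t\lambda)^M,\qquad W'=t^{-3M}Wt^{3M},\qquad w_j=W'^{-1}W^{-1}W'W .
\]
Both $W$ and $W'$ are products of conjugates of $\lambda$ by powers of $t$. So $w_j$ represents $1$, and it has length $24M$.

\begin{lemma}\label{lem:magnify}
Let $D$ be a van Kampen diagram for $w_j$, with base vertex labelled $1$. For every $\xi\in\Can$, some vertex label $\phi$ of $D$ satisfies $\kappa(\phi,\xi)>j-c_1$.
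\end{lemma}

\begin{proof}
Suppose that this fails for $\xi=(z,y)$, and choose an integer $\bar z\equiv z\pmod M$. For a vertex label $\phi$, write $\phi(\xi)=(z',y')$ and $\kappa=\kappa(\phi,\xi)$, and define
\[
\theta(\phi)=\bar z+\rho(\phi,\xi)\in\mathbb R,\qquad f(\phi)=y'_{j-\kappa}-y_j\in\Z/b .
\]
Put $\varepsilon=cq^{j-c_1}$, so that $(R+1)\varepsilon<M/2$. By \eqref{eq:cocycle}, $\theta$ changes by at most $\varepsilon$ along an edge.

Suppose that $f$ changes along the edge from $\phi$ to $\sigma\phi$. Observation~\ref{obs:digits}, applied to $\phi(\xi)$ with $i=j-\kappa$, gives $z'\equiv r\pmod{q^{j-\kappa}}$ with $|r|\le c$. Multiplying by $q^\kappa$, we see that $\theta(\phi)-q^\kappa r$ is $M$ times a $q$-adic integer. It also lies in $\Z[1/q]$, and hence in $M\Z$. Thus $f$ can change only along edges starting where $\theta$ is within $\varepsilon$ of $M\Z$.

Choose $\theta_0\in M(\Z+\frac12)$ with $\bar z+M<\theta_0<\bar z+3M$. Call a vertex \emph{left} if $\theta\le\theta_0$, and \emph{right} otherwise. If an edge or a face has both left and right vertices, then $\theta$ stays within $R\varepsilon$ of $\theta_0$ on it, and so $f$ is constant on its vertices. Define a $1$-cochain $\omega$ on $D$ as follows. An edge with $f=1$ from a left vertex to a right vertex gets the value $1$, its reverse gets $-1$, and all other edges get $0$. Then $\omega$ sums to zero around every face, and hence around $\partial D$.

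We now compute this sum directly. On $\partial D$ we have $\kappa=0$, and $\theta-\bar z$ is the walk of $w_j$. The value of $f$ changes exactly when $\lambda^{\pm1}$ is applied with $\theta\in M\Z$, which happens once in each of the four factors of $w_j$. The factors $W^{\pm1}$ stay on the left. Each of $W'^{\pm1}$ crosses to the right, changes $f$ there, and crosses back. So the four crossings are, in order: rightwards with $f=1$, leftwards with $f=2$, rightwards with $f=1$, and leftwards with $f=0$. Neither $2$ nor $0$ equals $1$ in $\Z/b$. The sum is therefore $2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:lower}
For all $q,b\ge2$, the Dehn function of $V_d(L_{q,b})$ satisfies $\delta(n)\succeq n^{1+\log_qb}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:magnify} and Observation~\ref{obs:measure}, every van Kampen diagram for $w_j$ has at least $d^{j-c_1}$ vertices. One of minimal area has at most $24q^j+R\cdot\Area(w_j)$ vertices. Since $d>q$, it follows that $\delta(24q^j)\ge d^j/C$ for large $j$. Finally, $d^j=(q^j)^{1+\log_qb}$.
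\end{proof}

It remains to put the two bounds together.

\begin{proof}[Proof of Main Theorem]
Let $d=qb$ and $\Gamma=V_d(L_{q,b})$. By Lemma~\ref{lem:example}, the group $L_{q,b}$ has a $(q,1)$-contracting set of exponent $\alpha$. So $\Gamma$ is finitely presented by Nekrashevych's Theorem, and its Dehn function is $\simeq n^\alpha$ by Corollary~\ref{cor:upper} and Proposition~\ref{prop:lower}. The commutator subgroup $[\Gamma,\Gamma]$ is simple, again by Nekrashevych's Theorem, and it has finite index by Lemma~\ref{lem:example}. It is therefore a finitely presented simple group with Dehn function $\simeq n^\alpha$.
\end{proof}

% --------------------------------------------------------------------

\end{document}
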